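\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\jX}{\langle X\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{hyp}{Assumption}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for nonelliptic NLS]{WKB analysis and finite time blow-up
for nonelliptic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

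\begin{abstract}
We construct smooth solutions to the nonelliptic (or hyperbolic) nonlinear
Schr\"odinger equation which have finite mass and energy, and blow up in
finite time. Every dimension $n\ge2$ and every signature are covered, for
suitable intervals of powers. This includes the three-dimensional model with
normal dispersion for all powers slightly larger than cubic, and the cubic
equation itself as soon as three directions are focusing. More generally, a
self-similar collapse in some of the variables persists under any polynomial
dispersion in the other ones, in which the blow-up set is an arbitrary compact
set. The proof is a WKB analysis whose small parameter is the distance to the
singularity.
\end{abstract}
\maketitle

\section{Introduction}

We study, for $X\in\R^n$, $\sigma>0$ and $1\le n_+\le n-1$, the equation
\begin{equation}\label{eq:hnls}
 i\partial_t u+\sum_{j=1}^{n_+}\partial_j^2u-\sum_{j=n_++1}^{n}\partial_j^2u
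 +|u|^{2\sigma}u=0 .
\end{equation}
The first $n_+$ directions are focusing, and the others are defocusing.
Changing the sign of the nonlinearity exchanges the two groups, up to complex
conjugation. The question is whether a solution with smooth and localized
initial data can cease to exist in finite time. We show that it can.

\smallbreak

Equation \eqref{eq:hnls} describes gravity wave packets on deep water when
$(n,n_+)=(2,1)$, and optical pulses in a medium with normal dispersion when
$(n,n_+)=(3,2)$; see \cite{SS}. For the local Cauchy problem, we refer to
Ghidaglia and Saut \cite{GS}. The conserved energy has no sign, and neither
has the variance which enters the virial identity. So the usual convexity
argument for blow-up is not available, and the existence of singular solutions
is a long-standing question; see \cite{GS,SS} and the survey \cite{SW}.

\smallbreak

Singular solutions of infinite mass are easy to obtain: take a blow-up
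solution of the focusing equation on $\R^{n_+}$, and let it be constant in the
other variables. Further special solutions of infinite mass are studied in
\cite{KNZ,CF}. The difficulty lies in localizing them. Formal and numerical
studies indicate that a generic localization stops the collapse, the pulse
being split by the defocusing direction \cite{LNM,FMP}. To our knowledge, no
blow-up solution in $H^1(\R^n)$ was known for any $\sigma$, $n$ and $n_+$. As
for the defocusing elliptic equation \cite{MRRS,BCGS}, such a solution has to
be constructed.

\smallbreak

It costs nothing to treat a larger class of equations. Write
$X=(x,z)\in\R^d\times\R^k$, with $d,k\ge1$ and $n=d+k$, and consider
\begin{equation}\label{eq:gen}
 i\partial_tu+\Delta_xu+Lu+|u|^{2\sigma}u=0,
\end{equation}
where $L$ acts on $z$ only. Our first assumption concerns the variable $z$,
and the second one the variable $x$.

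\begin{hyp}[Geometrical]\label{hyp:geom}
The dispersion in $z$ and the prescribed blow-up set are as follows:
\begin{itemize}
\item $L=\ell(-i\nabla_z)$, where $\ell$ is a real polynomial of degree at
most $m$, $m\ge2$, with no constant or linear term.
\item $K$ is a nonempty compact subset of $\R^k$.
\end{itemize}
\end{hyp}

Fix a smooth function $g\ge0$ on $\R^k$ whose zero set is $K$, and which
equals $1$ outside a bounded set. Let $h=e^{2-1/g}$, with $h=0$ on $K$. Then
$h$ is smooth, vanishes to infinite order on $K$, equals $e>2$ outside a
bounded set, and
\begin{equation}\label{eq:h}
 |\partial_z^\gamma h|\le C_{\gamma,\delta}\,h^{1-\delta},\qquad
 \forall\gamma\in\mathbb N^k,\ \forall\delta\in]0,1[ .
\end{equation}

\begin{hyp}[Analytical]\label{hyp:ana}
The elliptic equation on $\R^d$ has a self-similar profile of finite energy:
\begin{itemize}
\item $s_c:=\frac d2-\frac1\sigma\in]0,1[$.
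\item There exist $\omega\in\R$ and a nonzero radial function
$Q\in C^2(\R^d)\cap L^{2\sigma+2}(\R^d)$, with $\nabla Q\in L^2(\R^d)$, such
that
\begin{equation}\label{eq:Q}
 \Delta Q+i\Big(\mu Q+\frac12\,y\cdot\nabla Q\Big)+|Q|^{2\sigma}Q=0,\qquad
 \mu=\frac1{2\sigma}+i\omega .
\end{equation}
\end{itemize}
\end{hyp}

We rely on the following two existence results.

\begin{theo}[\cite{BMR,DS}]\label{theo:known}
Assumption~\ref{hyp:ana} is satisfied in the following cases:
\begin{enumerate}
\item $d\ge1$ and $\frac2d<\sigma<\frac2d+\eta_d$, for some $\eta_d>0$
\emph{(Bahri, Martel and Rapha\"el)}.
\item $d=3$ and $\sigma=1$ \emph{(Donninger and Sch\"orkhuber)}.
\end{enumerate}
\end{theo}

The usual normalization is
$\Delta\Psi-\Psi+ib(\Psi/\sigma+y\cdot\nabla\Psi)+|\Psi|^{2\sigma}\Psi=0$ with
$b>0$; then $Q(y)=(2b)^{-1/(2\sigma)}\Psi(y/\sqrt{2b})$ solves \eqref{eq:Q}
with $\omega=1/(2b)$. The proof of the second case is computer-assisted.

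Equation \eqref{eq:Q} means that $S(s,x):=s^{-\mu}Q(x/\sqrt s)$ solves, for
$s>0$, the \emph{reduced equation}
\begin{equation}\label{eq:red}
 -i\partial_sS+\Delta_xS+|S|^{2\sigma}S=0 .
\end{equation}
Here $s$ is the time left before the collapse. Set
$\Omega=([0,\infty[\times\R^d)\setminus\{(0,0)\}$.

\begin{lem}\label{lem:S}
Under Assumption~\ref{hyp:ana}, $S$ extends to a smooth function on $\Omega$,
which vanishes nowhere.
\end{lem}

This is essentially classical (see \cite[Chap.~7]{SS}). We give a proof in
Section~\ref{sec:red}.

\subsection{A semiclassical regime near the singularity}

Let each slice $z=\mathrm{const}$ collapse at its own time $T+h(z)$, that is,
consider $S(s,x)$ with $s=T-t+h(z)$. In the core $|x|\lesssim\sqrt s$, the time
derivative, the Laplacian in $x$ and the nonlinearity all have the size of a
multiplication by $1/s$. By \eqref{eq:h}, derivatives in $z$ cost only
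$s^{-\delta}$. So $L$ has relative size $s^{1-\delta}$, and behaves like a
semiclassical dispersion. This requires a degenerate minimum of $h$: for
$h(z)=|z|^2$ and $L=-\Delta_z$, all the terms would have the same size.

Our treatment of this regime resembles the WKB analysis of Carles \cite{Carles},
which extends that of Grenier \cite{Grenier}. In \cite{Carles}, the phase is
split into an exact solution of the eikonal equation, which is unbounded, and a
correction. The amplitude is complex, and its equation contains the dispersion
as a skew-symmetric term, which drops out of the energy estimates. These
estimates are closed by trading derivatives for powers of the space variable.
None of these three devices depends on the sign of the dispersion. They have analogues here,
with \eqref{eq:red} in place of the eikonal equation. The hyperbolic
symmetrizer of \cite{Grenier,Carles}, which requires a defocusing equation, is
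not needed. Indeed the nonlinear potential is $O(1/(T-t))$, so it costs only a
power of $T-t$, and we make the error smaller than any such power.

\begin{theo}\label{theo:main}
Let Assumptions~\ref{hyp:geom} and \ref{hyp:ana} be satisfied, and let $N>n/2$
be an integer. There exist $T>0$ and a solution
$u\in C^\infty([0,T[;H^\infty(\R^n))$ to \eqref{eq:gen}, with
$|\partial_X^\alpha u(0,X)|\le C_\alpha\jX^{-N}$ for all $\alpha$, such that:
\begin{enumerate}
\item $u$ extends smoothly to the complement of $\{T\}\times\{0\}\times K$ in
$[0,T]\times\R^n$, and is bounded outside any neighborhood of this set.
\item With $s=T-t+h(z)$, we have $u=S(s,x)(1+a)$ in the region
$s+|x|^2\le1$, where $|a|\le C(s+|x|^2)^{1/2}$ and $|\nabla_xa|\le C$.
\item As $t\to T$,
\[
 (T-t)^{\frac1{2\sigma}}\|u(t)\|_{L^\infty}\to\|Q\|_{L^\infty},\qquad
 \|\nabla_xu(t)\|_{L^2}\to\infty .
\]
\end{enumerate}
In particular, $u$ blows up at time $T$, exactly on $\{0\}\times K$.
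\end{theo}

Bounded solutions in $C([0,T'];L^2)$ are unique, by the $L^2$ estimate for
the difference. So $T$ is the lifespan of \emph{the} solution with initial data
$u(0)$.

\subsection{The nonelliptic equation}

For $d\le n_+$, let $x$ denote the first $d$ coordinates and $z$ the other
ones. Then \eqref{eq:hnls} is of the form \eqref{eq:gen}, and
Theorems~\ref{theo:known} and \ref{theo:main} yield an unconditional result.

\begin{theo}\label{theo:hnls}
Let $1\le n_+\le n-1$. Suppose that one of the following holds:
\begin{itemize}
\item $\sigma=1$ and $n_+\ge3$.
\item $\frac2d<\sigma<\frac2d+\eta_d$ for some integer $d$ with
$1\le d\le n_+$.
\end{itemize}
Then there exists $u_0\in H^\infty(\R^n)$, with $|X|u_0\in L^2(\R^n)$, such
that the solution to \eqref{eq:hnls} with initial data $u_0$ blows up in finite
time, both in $H^1$ and in $L^\infty$.
\end{theo}

The choice $d=1$ is available for every dimension and every signature. For the
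model with normal dispersion,
\[
 i\partial_tu+\partial_1^2u+\partial_2^2u-\partial_3^2u+|u|^{p-1}u=0,
\]
we obtain blow-up for all $p>3$ sufficiently close to $3$.

\begin{rema}[What is not proved]
The cubic equation with $n_+\le2$ is not covered. When $n_+=2$, the reduced
equation is $L^2$-critical, and has no profile of finite energy. For a general
$\sigma>2/n_+$, the smallest integer $d>2/\sigma$ satisfies $d\le n_+$ and
$0<s_c\le1/2$. Theorem~\ref{theo:main} then reduces the question to the
existence of a solution to the ordinary differential equation \eqref{eq:Q},
which we do not address. We make no claim of stability.
\end{rema}

\begin{rema}
Global existence for $n=2$ and all odd powers is asserted in \cite{Totz}.
Theorem~\ref{theo:hnls} involves no odd power when $n=2$. However, by
Theorem~\ref{theo:main}, that assertion is incompatible with
Assumption~\ref{hyp:ana} for $d=1$ and an integer $\sigma\ge3$.
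\end{rema}

\begin{rema}[Other dispersions]
Theorem~\ref{theo:main} applies to third order dispersion, and to anisotropic
fourth order dispersion of the type considered in \cite{FIS}. It also applies
to the elliptic case $L=\Delta_z$, where it gives blow-up on a segment or on a
Cantor set. Compare with the finite sets of \cite{Merle} and the spheres of
\cite{Raphael,RS}.
\end{rema}

Several ingredients come from other works. Solving backward from the blow-up
time goes back to \cite{Merle,BW}. A blow-up time which depends on the point,
with a very flat minimum on a given compact set, is used in \cite{CMZ,CHM} for
a nonconservative equation whose reduced model is an ordinary differential
equation in time. Self-similar profiles are lifted to a higher dimension in
\cite{MRS}, for the heat equation. Non-smooth powers are handled through
nonvanishing solutions, as in \cite{CN}.

\smallbreak

After the proof of Lemma~\ref{lem:S} in Section~\ref{sec:red}, we show in
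Section~\ref{sec:lin} that the linearized reduced equation is solvable at every
order, with no spectral assumption on $Q$. The WKB approximation is built in
Section~\ref{sec:wkb}. It is justified in Section~\ref{sec:rem}, which ends the
proof of Theorem~\ref{theo:main}.

\section{The reduced equation}\label{sec:red}

We write $F(v)=|v|^{2\sigma}v$ and $r=|y|$. In dimension one, radial means
even. A function is \emph{rapidly decreasing} if all its derivatives are
$O(r^{-M})$ for every $M$.

\begin{proof}[Proof of Lemma~\ref{lem:S}]
Equation \eqref{eq:Q} reads $\cD Q=-F(Q)$, where
\[
 \cD v=v''+\Big(\frac{d-1}r+\frac{ir}2\Big)v'+i\mu v .
\]
In the variable $-ir^2/4$, $\cD v=0$ is Kummer's equation with parameters
$(\mu,d/2)$. Therefore (see \cite[Chap.~7]{Olver}), it has two solutions such
that, as $r\to\infty$,
\begin{align*}
 e_1&=r^{-2\mu}\big(1+O(r^{-2})\big), & e_1'&=O(r^{-1-1/\sigma}),\\
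 |e_2|&\sim r^{1/\sigma-d}, & |e_2'|&\sim\tfrac12r^{1+1/\sigma-d}.
\end{align*}
The modulus of their Wronskian is a positive multiple of $r^{1-d}$. If
$\cD v=G$, the variation of constants gives
$(v,v')=c_1(e_1,e_1')+c_2(e_2,e_2')$, with
\begin{equation}\label{eq:var}
 |c_1'|\le Cr^{1/\sigma-1}|G|,\qquad |c_2'|\le Cr^{d-1/\sigma-1}|G|,
 \qquad r\ge1 .
\end{equation}

\emph{Decay.} Since $d-1/\sigma>1/\sigma$, \eqref{eq:var} shows that
$Y=r^{1/\sigma}|Q|$ satisfies
\[
 Y(r)\le C+C\int_1^r|Q(r')|^{2\sigma}\,Y(r')\frac{dr'}{r'} .
\]
By H\"older's inequality, $Q\in L^{2\sigma+2}$ implies
$\int_1^\infty|Q|^{2\sigma}dr/r<\infty$. Gronwall's lemma yields
$Q=O(r^{-1/\sigma})$.

\emph{Absence of oscillations.} Let $\kappa\ge1/\sigma$. We claim that if
$\cD v=O(r^{-\kappa-2})$ and $v'\in L^2(r^{d-1}dr)$ near infinity, then for
some $c\in\C$,
\begin{equation}\label{eq:claim}
 v=ce_1+O(r^{-\kappa-2}),\qquad v'=ce_1'+O(r^{-\kappa-1}).
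\end{equation}
Indeed, $d-1/\sigma-\kappa-2\le2s_c-2<0$, so $c_1'$ and $c_2'$ are integrable.
Integrating them from infinity gives \eqref{eq:claim}, up to the additional
terms $c_2(\infty)e_2$ and $c_2(\infty)e_2'$. Since $s_c<1$, the function
$r^{-1-1/\sigma}$ belongs to $L^2(r^{d-1}dr)$ near infinity, while $e_2'$ does
not. Hence $c_2(\infty)=0$. We apply this to $v=Q$ with $\kappa=1/\sigma$, and
keep the notation $c$ for the constant.

\emph{Nonvanishing.} Multiply \eqref{eq:Q} by $\overline Q$, take the imaginary
part, and integrate:
\begin{equation}\label{eq:flux}
 r^{d-1}\IM(\overline QQ')+\frac{r^d}4|Q|^2
 =\frac{s_c}2\int_0^r|Q(r')|^2\,r'^{\,d-1}dr' .
\end{equation}
By uniqueness for the radial equation, $Q(0)\ne0$. So the right hand side is
positive and increasing for $r>0$, and $Q$ never vanishes. By elliptic
regularity, $Q$ is smooth. If we had $c=0$, the left hand side of
\eqref{eq:flux} would be $O(r^{2s_c-4})$ by \eqref{eq:claim}, which is
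impossible. Thus $c\ne0$.

\emph{Expansion at infinity.} For $Q_\infty=r^{-2\mu}q(\tau)$ and
$\tau=r^{-2}$, we compute
\[
 \cD Q_\infty+F(Q_\infty)=r^{-2\mu-2}\big(-iq'+p(\tau\partial_\tau)q+F(q)\big),
\]
where $p(\lambda)=(2\mu+2\lambda)(2\mu+2\lambda+2-d)$. Since $F$ is smooth near
$c$, the condition $q(0)=c$ determines recursively a formal power series which
cancels the right hand side. By Borel's lemma, it is the Taylor series of a
smooth function $q$. The difference $v=Q-Q_\infty$ is $O(r^{-1/\sigma-2})$, and
for large $r$,
\[
 |\cD v|\le Cr^{-2}|v|+C_Mr^{-M},\qquad\forall M .
\]
If $v=O(r^{-\kappa})$ with $\kappa>1/\sigma$, then \eqref{eq:claim} holds, and
its constant must be zero. By induction, $v$ and $v'$ decay faster than any
power. The same holds for the higher derivatives, by differentiating the
equation: since $|Q|$ and $|Q_\infty|$ are comparable to $r^{-1/\sigma}$, the
derivatives of $F$ which appear grow at most polynomially.

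We infer that $r^{2\mu}Q(r)=\widetilde q(r^{-2})$, with $\widetilde q$ smooth
on $[0,\infty[$ and $\widetilde q(0)=c\ne0$. For $x\ne0$, we have
$S(s,x)=|x|^{-2\mu}\widetilde q(s/|x|^2)$, and the lemma follows.
\end{proof}

\section{Solvability of the linearized equation}\label{sec:lin}

On $\Omega$, let $\rho=s+|x|^2$. We say that $f\in C^\infty(\Omega)$ is
\emph{homogeneous of degree} $\nu\in\C$ if it is radial in $x$, and
$f(\lambda^2s,\lambda x)=\lambda^{2\nu}f(s,x)$ for $\lambda>0$. Equivalently,
$f=s^\nu\varphi(|x|/\sqrt s)$, where $\varphi(|y|)$ is smooth on $\R^d$ and
$r^{-2\nu}\varphi(r)$ is a smooth function of $r^{-2}\in[0,1]$. For $j\in\Z$,
let $\cH_j$ be the space of finite sums of functions $(\log\rho)^lf$, with
$l\in\mathbb N$ and $f$ homogeneous of degree $j$.

Since $\Omega$ is simply connected, Lemma~\ref{lem:S} allows us to write
$S=e^{\Phi_0}$, with $\Phi_0$ smooth. The function $\Phi_0+\mu\log\rho$ is
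homogeneous of degree $0$. Hence $\Phi_0\in\cH_0$. Also,
$|S|^{2\sigma}\in\cH_{-1}$, and $|S|$ is comparable to $\rho^{-1/(2\sigma)}$.
Linearizing \eqref{eq:red} with respect to the complex phase leads to the
$\R$-linear operator
\[
 \cL\psi=-i\partial_s\psi+\Delta_x\psi+2\nabla_x\Phi_0\cdot\nabla_x\psi
 +2\sigma|S|^{2\sigma}\RE\psi .
\]
Here and below, the dot product is bilinear.

\begin{prop}\label{prop:lin}
For every $j\in\Z$, $\cL$ maps $\cH_j$ onto $\cH_{j-1}$.
\end{prop}

The point is that the solution is smooth up to $s=0$. Resonances may occur, but
they only produce logarithms.

\begin{proof}
\emph{Reduction to homogeneous sources.} Let
\[
 J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 E=\begin{pmatrix}1&1\\1&1\end{pmatrix},
\]
and consider the $\C$-linear operator, acting on pairs $\Psi=(\psi_1,\psi_2)$,
\[
 \mathbb L\Psi=-iJ\partial_s\Psi+\Delta_x\Psi
 +2\operatorname{diag}\big(\nabla_x\Phi_0,\nabla_x\overline{\Phi_0}\big)
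 \cdot\nabla_x\Psi+\sigma|S|^{2\sigma}E\Psi .
\]
If $\mathbb L\Psi=(f,\overline f)$, then
$\psi=\frac12(\psi_1+\overline{\psi_2})$ solves $\cL\psi=f$. So it is enough to
solve $\mathbb L\Psi=(\log\rho)^lG$ in $\cH_j^2$, for a pair $G$ which is
homogeneous of degree $j-1$.

Set $G_\nu=\rho^{\nu-j}G$. We shall find a meromorphic map $\nu\mapsto\Psi_\nu$
from $\C$ to $C^\infty(\Omega)^2$, such that $\Psi_\nu$ is homogeneous of
degree $\nu$ and $\mathbb L\Psi_\nu=G_\nu$. Then
\[
 \Psi=l!\,\operatorname*{Res}_{\nu=j}\frac{\Psi_\nu}{(\nu-j)^{l+1}}
\]
solves $\mathbb L\Psi=(\log\rho)^lG$. It belongs to $\cH_j^2$, since $\Psi_\nu$
is the product of $\rho^\nu$ and a meromorphic family of degree $0$.

With $\Psi_\nu=s^\nu\varphi(r)$, $G_\nu=s^{\nu-1}g_\nu(r)$ and $r=|x|/\sqrt s$,
the equation becomes
\begin{equation}\label{eq:ode}
 \varphi''+\Big(\frac{d-1}r+\frac{ir}2J+B\Big)\varphi'
 +\big(\sigma|Q|^{2\sigma}E-i\nu J\big)\varphi=g_\nu ,
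\end{equation}
where $B=2\operatorname{diag}(Q'/Q,\overline{Q'}/\overline Q)$. By
Lemma~\ref{lem:S}, $rB$ and $r^2|Q|^{2\sigma}$ are smooth functions of
$r^{-2}\in[0,1]$.

\emph{Solutions near the origin.} For $v_0\in\C^2$, the conditions
$\varphi(0)=v_0$ and $\varphi'(0)=0$ turn \eqref{eq:ode} into a linear Volterra
equation. It has a unique solution, which is entire in $\nu$ and affine in
$v_0$. By interior elliptic estimates, $\varphi(|y|)$ is smooth, and is entire
with values in $C^\infty(\R^d)$.

\emph{Solutions near infinity.} We claim that for $v_\infty\in\C^2$, there is a
unique solution on $[1,\infty[$ of the form $\varphi=r^{2\nu}f(r^{-2})$, with
$f\in C^\infty([0,1])$ and $f(0)=v_\infty$, and that $f$ is entire in $\nu$ and
affine in $v_\infty$. In the variable $\tau=r^{-2}$, \eqref{eq:ode} reads
\[
 -iJf'+p_\nu(\tau,\tau\partial_\tau)f=\widetilde g_\nu(\tau),
\]
where $p_\nu$ has order two in $\tau\partial_\tau$, and where its coefficients
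and $\widetilde g_\nu$ are smooth on $[0,1]$ and entire in $\nu$. Thus
$v_\infty$ determines all the Taylor coefficients of $f$ at $0$, and they are
entire. Fix a disc $|\nu|\le\nu_0$. Borel's construction, with cut-offs
independent of $\nu$, gives a function which is holomorphic in $\nu$, and which
solves \eqref{eq:ode} up to a rapidly decreasing error, uniformly on this disc.

To remove the error, consider \eqref{eq:ode} with a rapidly decreasing source
$f_0$. The unknown $Y=(\varphi-2iJ\varphi'/r,\ \varphi'/r)$ solves
\[
 Y'=-\frac{ir}2\operatorname{diag}(0,J)\,Y+\frac1rA_\nu(r)Y
 +\frac1r(-2iJf_0,f_0),
\]
where $A_\nu$ is affine in $\nu$ and bounded for $r\ge1$, $|\nu|\le\nu_0$. The
first matrix is skew-Hermitian. So the fundamental matrix satisfies
$\|\mathcal E_\nu(r,r')\|\le(r'/r)^C$ for $1\le r\le r'$. Duhamel's formula
from $r'=\infty$ then gives a solution which decays faster than any power and
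is holomorphic in $\nu$. Its derivatives decay in the same way, from the
equation. The same bound shows that the homogeneous equation has no nonzero
rapidly decreasing solution. This proves existence and uniqueness. In
particular, $f$ does not depend on $\nu_0$, and the claim follows.

\emph{Matching.} Equating the values of $(\varphi,\varphi')$ at $r=1$ yields a
linear system for $(v_0,v_\infty)\in\C^4$, whose matrix $W(\nu)$ and right hand
side are entire. By Cramer's rule, it remains to show that $\det W$ is not
identically zero. Take $\nu$ real, with
\begin{equation}\label{eq:nu}
 \frac1{2\sigma}-\frac d4-\nu>\sigma\|Q\|_{L^\infty}^{2\sigma}.
\end{equation}
A vector in the kernel of $W(\nu)$ gives a smooth solution $\varphi$ to the
homogeneous equation on $\R^d$, with $|\varphi|+r|\varphi'|=O(r^{2\nu})$ at
infinity. By \eqref{eq:Q}, $\zeta_1=Q\varphi_1$ solves
\[
 \Delta\zeta_1+i\Big((\mu-\nu)\zeta_1+\frac12y\cdot\nabla\zeta_1\Big)
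 +(\sigma+1)|Q|^{2\sigma}\zeta_1+\sigma|Q|^{2\sigma}Q\varphi_2=0 .
\]
Multiply by $\overline{\zeta_1}$, integrate, and take the imaginary part. The
integrations by parts are justified, since $4\nu-2/\sigma<-d$. With
$\zeta_2=\overline Q\varphi_2$, we get
\[
 \Big(\frac1{2\sigma}-\frac d4-\nu\Big)\|\zeta_1\|_{L^2}^2
 \le\sigma\|Q\|_{L^\infty}^{2\sigma}\|\zeta_1\|_{L^2}\|\zeta_2\|_{L^2}.
\]
The second equation gives the same inequality with the indices exchanged. By
\eqref{eq:nu}, $\varphi=0$, hence $v_0=v_\infty=0$.
\end{proof}

\section{Construction of the WKB approximation}\label{sec:wkb}

From now on, we replace $t$ by $T-t$. We look for a solution, singular at
$t=0$, to
\begin{equation}\label{eq:rev}
 -i\partial_tu+Pu+F(u)=0,\qquad P=\Delta_x+L,\qquad 0<t\le T .
\end{equation}
Through $s=t+h(z)$, we regard functions on $\Omega$ as functions of $(t,X)$.
Then $\partial_s=\partial_t$, and
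\[
 \rho=t+\rho_0(X),\qquad\rho_0(X)=h(z)+|x|^2 .
\]
The set $\{t\ge0,\ \rho\le2\}$ is bounded, and $\rho$ vanishes only for $t=0$
and $X\in\{0\}\times K$.

\begin{prop}\label{prop:app}
There exists a smooth function $\Phi$ on $\{0\le t\le1,\ \rho>0\}$ such that
$U=e^\Phi$ and $R=-i\partial_tU+PU+F(U)$ satisfy, for $0<t\le1$ and all $b$,
$\alpha$, $M$:
\begin{gather}
 C^{-1}\jX^{-N}\le|U|\le C\min(1,\rho)^{-\frac1{2\sigma}}\jX^{-N},
 \label{eq:U1}\\
 |\partial_t^b\partial_X^\alpha U|\le C_{b,\alpha}\,t^{-2b-|\alpha|}|U|,
 \label{eq:U2}\\
 |\partial_t^b\partial_X^\alpha R|\le C_{b,\alpha,M}\,t^M\jX^{-M}.
 \label{eq:R}
\end{gather}
Moreover, in the region $\rho\le1$,
\begin{equation}\label{eq:U3}
 |\Phi-\Phi_0|\le C\rho^{1/2},\qquad|\nabla_x(\Phi-\Phi_0)|\le C .
\end{equation}
\end{prop}

We have $R=U\cN(\Phi)$, where
\[
 \cN(\Phi)=-i\partial_t\Phi+\Delta_x\Phi+\nabla_x\Phi\cdot\nabla_x\Phi
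 +e^{2\sigma\RE\Phi}+\cM(\Phi),\qquad\cM(\Phi)=e^{-\Phi}Le^{\Phi}.
\]
By Assumption~\ref{hyp:geom}, $\cM(\Phi)$ is a linear combination of products
$\prod_i\partial_z^{\gamma_i}\Phi$, with $|\gamma_i|\ge1$ and
$\sum_i|\gamma_i|\ge2$. We first cancel $\cN(\Phi)$ to infinite order at
$\rho=0$, and then at $t=0$ and at spatial infinity. Fix
$\chi\in C_0^\infty(]-2,2[;\R)$, equal to $1$ on $[-1,1]$.

\subsection{The cascade of equations}

Let $\cG_j$ be the space of finite sums of functions $p(z)f(s,x)$, where $p$ is
a product of $l\ge0$ derivatives of $h$ of positive order, and
$f\in\cH_{j-l}$. These spaces are stable under conjugation, and
\begin{gather*}
 \cG_j\cG_{j'}\subset\cG_{j+j'},\qquad
 \nabla_x\cG_j\cdot\nabla_x\cG_{j'}\subset\cG_{j+j'-1},\\
 \partial_t\cG_j+\Delta_x\cG_j\subset\cG_{j-1},\qquad
 \partial_{z_i}\cG_j\subset\cG_j .
\end{gather*}
The last inclusion is the important one. It holds because
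$\partial_{z_i}(pf)=(\partial_{z_i}p)f+p\,\partial_{z_i}h\,\partial_sf$. Since
$p$ is real and does not depend on $(t,x)$, Proposition~\ref{prop:lin} shows
that $\cL$ maps $\cG_j$ onto $\cG_{j-1}$.

Because $S$ solves \eqref{eq:red},
\begin{equation}\label{eq:casc}
\begin{aligned}
 \cN(\Phi_0+\psi)={}&\cL\psi+\nabla_x\psi\cdot\nabla_x\psi+\cM(\Phi_0+\psi)\\
 &+|S|^{2\sigma}\big(e^{2\sigma\RE\psi}-1-2\sigma\RE\psi\big).
\end{aligned}
\end{equation}
Insert the formal series $\psi=\sum_{j\ge1}\Phi_j$, with $\Phi_j\in\cG_j$,
expand the exponential, and order the terms according to the above rules. The
term of degree $j-1$ is $\cL\Phi_j+\Gamma_{j-1}$, where
$\Gamma_{j-1}\in\cG_{j-1}$ involves only $\Phi_0,\dots,\Phi_{j-1}$. So we can
choose the $\Phi_j$ by induction, in such a way that all these terms vanish.
For instance, if $k=1$ and $L=-\partial_z^2$, the first equation is
\[
 \cL\Phi_1=h''\,\frac{\partial_sS}S+(h')^2\,\frac{\partial_s^2S}S .
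\]

To sum the series, let $\cO_j$ be the space of smooth functions on
$\{t\ge0,\ 0<\rho\le2\}$ such that
\[
 |\partial_t^b\partial_x^\beta\partial_z^\gamma f|
 \le C_{b,\beta,\gamma,\delta}\,\rho^{\,j-b-|\beta|/2-\delta},\qquad
 \forall b,\beta,\gamma,\quad\forall\delta>0 .
\]
By homogeneity, \eqref{eq:h} and the inequality $h\le\rho$, we have
$\cG_j\subset\cO_j$. In particular $\rho\in\cO_1$, and the family
$(\chi(\lambda\rho))_{\lambda\ge1}$ is bounded in $\cO_0$. We can therefore
choose $\lambda_j\ge2$, increasing to infinity, so that
\[
 \big|\partial_t^b\partial_x^\beta\partial_z^\gamma
 \big(\chi(\lambda_j\rho)\Phi_j\big)\big|\le2^{-j}\rho^{\,j-1-b-|\beta|/2}
 \qquad\text{for }b+|\beta|+|\gamma|\le j .
\]
The function $\psi=\sum_{j\ge1}\chi(\lambda_j\rho)\Phi_j$ then satisfies
$\psi-\sum_{1\le i<j}\Phi_i\in\cO_j$ for every $j\ge1$. In particular
$\psi\in\cO_1$ is bounded. Applying Taylor's formula to the exponential in
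\eqref{eq:casc}, we obtain
\begin{equation}\label{eq:flat}
 \cN(\Phi_0+\psi)\in\bigcap_{j}\cO_j .
\end{equation}

\subsection{Correction away from the singularity}

For $0\le t\le1$, set
\[
 \Phi^\flat=\chi(\rho)(\Phi_0+\psi)-(1-\chi(\rho))N\log\jX .
\]
By \eqref{eq:flat}, all the derivatives of $\cN(\Phi^\flat)$ are $O(\rho^M)$
for every $M$ as $\rho\to0$. For large $|X|$, $\Phi^\flat=-N\log\jX$ does not
depend on $t$. Since $2\sigma N>\sigma d>2$, both $e^{2\sigma\RE\Phi^\flat}$
and $\cN(\Phi^\flat)$ are there symbols of order $-2$. For a correction
$\theta$, we have
\begin{equation}\label{eq:theta}
\begin{aligned}
 \cN(\Phi^\flat+\theta)={}&\cN(\Phi^\flat)-i\partial_t\theta+\Delta_x\theta
 +\nabla_x(2\Phi^\flat+\theta)\cdot\nabla_x\theta\\
 &+e^{2\sigma\RE\Phi^\flat}\big(e^{2\sigma\RE\theta}-1\big)
 +\cM(\Phi^\flat+\theta)-\cM(\Phi^\flat).
\end{aligned}
\end{equation}
Let $\cF$ be the Fr\'echet space of the smooth functions on $\R^n$ such that
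\[
 |\partial^\alpha f|\le C_{\alpha,M}\min(1,\rho_0)^M\jX^{-|\alpha|},\qquad
 \forall\alpha,M .
\]
Insert $\theta=\sum_{j\ge1}t^j\theta_j(X)$ into \eqref{eq:theta}, and cancel
the Taylor series at $t=0$, on the set $\{\rho_0>0\}$. The coefficient of $t^j$
gives
\[
 i(j+1)\theta_{j+1}=\frac1{j!}\,\partial_t^j\cN(\Phi^\flat)\big|_{t=0}+\Pi_j ,
\]
where $\Pi_j$ is a polynomial without constant term in
$\theta_1,\dots,\theta_j$, their conjugates and their derivatives.

We check by induction that $\jX^{2j}\theta_j\in\cF$. Near $\{\rho_0=0\}$, the
coefficients of $\Pi_j$ and their derivatives are bounded by negative powers of
$\rho_0$. So all the derivatives of $\theta_{j+1}$ are $O(\rho_0^M)$ for every
$M$, and $\theta_{j+1}$ extends smoothly by zero. For large $|X|$, each term of
$\Pi_j$ contains at least two space derivatives or the factor
$\jX^{-2\sigma N}$, and the indices of the $\theta_i$ which it contains add up
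to $j$. So $\theta_{j+1}$ is a symbol of order $-2j-2$.

Borel's lemma provides $\Theta\in C^\infty([0,1];\cF)$ whose Taylor series at
$\tau=0$ is $\sum_{j\ge1}\tau^j\jX^{2j}\theta_j$. We set
\[
 \theta(t,X)=\Theta\big(t\jX^{-2},X\big),\qquad\Phi=\Phi^\flat+\theta .
\]

\begin{proof}[Proof of Proposition~\ref{prop:app}]
All the derivatives of $\theta$ are bounded, and are $O(\rho^M)$ for every $M$.
Together with $\psi\in\cO_1$, this gives \eqref{eq:U1} and \eqref{eq:U3}. Since
$\Phi_0\in\cO_0$ and $\rho\ge t$, we have
$|\partial_t^b\partial_X^\alpha\Phi|\le Ct^{-2b-|\alpha|}$ for
$(b,\alpha)\ne0$, hence \eqref{eq:U2}.

For $X$ in a bounded set, \eqref{eq:theta} shows that all the derivatives of
$\cN(\Phi)$ are bounded. Its Taylor series at $t=0$ vanishes on the dense set
$\{\rho_0>0\}$. So all its derivatives are $O(t^M)$ for every $M$. For large
$|X|$, $\jX^2\cN(\Phi)$ is a smooth function of $\tau=t\jX^{-2}$ with values in
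the symbols of order $0$, and its Taylor series at $\tau=0$ vanishes. So all
its derivatives are $O(\tau^M)$ for every $M$. With \eqref{eq:U1} and
\eqref{eq:U2}, this yields \eqref{eq:R}.
\end{proof}

\section{Justification of the approximation}\label{sec:rem}

We seek a solution to \eqref{eq:rev} of the form $u=U+w$, where
\begin{equation}\label{eq:w}
 w(t)=-i\int_0^te^{-i(t-t')P}\big(F(U+w)-F(U)+R\big)(t')\,dt' .
\end{equation}
The whole dispersion, $L$ included, is now kept in the propagator, which is
unitary on $L^2$ whatever the signature. As in \cite{Carles}, we estimate
derivatives and momenta together. Here one power of $X$ is worth $m-1$
derivatives:
\[
 \|w\|_{\Sigma^l}=\sum_{(m-1)|\beta|+|\alpha|\le l}
 \|X^\beta\partial^\alpha w\|_{L^2},\qquad
 \|w\|_{l,t}=\sum_{i=0}^lt^i\|w\|_{\Sigma^i}.
\]
On the Fourier side, a derivative falling on the symbol of $e^{-itP}$ produces
a polynomial of degree at most $m-1$. So $e^{-itP}$ is bounded on each
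$\Sigma^i$, uniformly for $|t|\le1$, and
\begin{equation}\label{eq:prop}
 \|e^{-i(t-t')P}f\|_{l,t}\le C_l\,(t/t')^l\,\|f\|_{l,t'},\qquad
 0<t'\le t\le1 .
\end{equation}
Set $l_0=2(m-1)N+2n+2$. By Sobolev embedding and \eqref{eq:U1},
\begin{equation}\label{eq:sob}
 |\partial^\gamma w|\le C_l\|w\|_{\Sigma^{l-1}}|U|\qquad
 \text{for }l\ge l_0,\ |\gamma|\le l/2 .
\end{equation}

\begin{lem}\label{lem:tame}
Let $l\ge l_0$, $A>0$ and $0<t\le1$. If $w\in\mathcal S(\R^n)$ satisfies
$|w|\le|U(t)|/2$ and $\|w\|_{\Sigma^{l-1}}\le A$, then
\[
 \|F(U+w)-F(U)\|_{l,t}\le\frac{C(l,A)}t\,\|w\|_{l,t}.
\]
\end{lem}

\begin{proof}
Write $F(U+w)-F(U)=\int_0^1F'(U+\lambda w)w\,d\lambda$, where $F$ is viewed as
a map on $\R^2$. Since $|U+\lambda w|$ is comparable to $|U|$, we have
$|F^{(j+1)}(U+\lambda w)|\le C_j|U|^{2\sigma-j}$. For $|\alpha|\le l$, the
derivative $\partial^\alpha$ of the integrand is a sum of terms in which
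$F^{(j+1)}(U+\lambda w)$ acts on $j+1$ factors. These factors are derivatives
of $U$ or of $w$, their orders add up to $|\alpha|$, and at least one of them
involves $w$.

Among the derivatives of $w$, keep one of highest order, $\partial^\gamma w$.
The other ones have order at most $l/2$. By \eqref{eq:sob} and \eqref{eq:U2},
each of the $j$ remaining factors is bounded by $Ct^{-i}|U|$, where $i$ is its
order. Since $|U|^{2\sigma}\le C/t$ by \eqref{eq:U1}, we get
\[
 \big|\partial^\alpha\big(F(U+w)-F(U)\big)\big|\le\frac{C(l,A)}t
 \sum_{|\gamma|\le|\alpha|}t^{|\gamma|-|\alpha|}|\partial^\gamma w| .
\]
For $(m-1)|\beta|+|\alpha|\le i\le l$, multiply by $t^i|X^\beta|$ and take the
$L^2$ norm. The lemma follows.
\end{proof}

\begin{prop}\label{prop:w}
There exist $T\in]0,1]$ and a solution $w\in C^\infty(]0,T];\mathcal S(\R^n))$
to \eqref{eq:w}, such that $|w|\le|U|/2$ and
$|\partial_t^b\partial_X^\alpha w|\le C_{b,\alpha,M}\,t^M\jX^{-M}$ for all $b$,
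$\alpha$, $M$.
\end{prop}

\begin{proof}
Let $w_0=0$, and let $w_{j+1}$ be the right hand side of \eqref{eq:w} evaluated
at $w_j$. As long as $|w_j|\le|U|/2$, Lemma~\ref{lem:tame} and \eqref{eq:R}
show that the iterates are continuous with values in $\mathcal S$, where they
are $O(t^M)$ for every $M$. If in addition $\|w_j\|_{\Sigma^{l-1}}\le A$, then
by \eqref{eq:prop},
\begin{equation}\label{eq:it}
 \|w_{j+1}(t)\|_{l,t}\le C_1\int_0^t\Big(\frac t{t'}\Big)^l
 \Big(\frac{\|w_j(t')\|_{l,t'}}{t'}+\|R(t')\|_{l,t'}\Big)dt',
\end{equation}
with $C_1=C_1(l,A)\ge1$. Take any $M\ge l+2C_1$. By \eqref{eq:R}, there exists
$B=B(l,M)$ such that $\|R(t)\|_{l,t}\le Bt^{M-1}$. Then \eqref{eq:it} gives
\begin{equation}\label{eq:impl}
 \|w_j(t)\|_{l,t}\le Bt^M\quad\Longrightarrow\quad
 \|w_{j+1}(t)\|_{l,t}\le\frac{2C_1}{M-l}\,Bt^M\le Bt^M .
\end{equation}

\emph{Choice of $T$.} Apply this with $l=l_0$, $A=1$ and one admissible value
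of $M$. The bound in \eqref{eq:impl} implies
$\|w_j\|_{\Sigma^{l_0}}\le Bt^{M-l_0}$. Fix $T$ so small that, for $t\le T$,
this forces $\|w_j\|_{\Sigma^{l_0}}\le1$ and, by \eqref{eq:sob},
$|w_j|\le|U|/2$. By induction on $j$, these bounds hold on $]0,T]$ for all the
iterates.

\emph{Higher norms.} Let $l>l_0$, and suppose that the iterates are bounded in
$\Sigma^{l-1}$ on $]0,T]$, uniformly in $j$. Take this bound as $A$. Then
\eqref{eq:impl} gives $\|w_j(t)\|_{l,t}\le B(l,M)t^M$ for all $j$ and all large
$M$, on the same interval. In particular, the iterates are bounded in
$\Sigma^l$. By induction on $l$, $t^{-M}w_j(t)$ is bounded in $\mathcal S$ for
every $M$, uniformly in $j$ and $t\in]0,T]$.

\emph{Convergence.} Since $|w_j|\le|U|/2$ and $|U|^{2\sigma}\le C/t$,
\[
 \|(w_{j+1}-w_j)(t)\|_{L^2}\le C_2\int_0^t
 \|(w_j-w_{j-1})(t')\|_{L^2}\frac{dt'}{t'} .
\]
For $M\ge2C_2$, the differences decay geometrically in the norm
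$\sup_{0<t\le T}t^{-M}\|\cdot\|_{L^2}$. The limit $w$ solves \eqref{eq:w}, and
inherits the bounds in $\mathcal S$. The time derivatives are then estimated by
differentiating
\[
 \partial_tw=-i\big(Pw+F(U+w)-F(U)+R\big),
\]
and using \eqref{eq:U2} and \eqref{eq:R}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The function $u=U+w$ solves \eqref{eq:rev} on $]0,T]$, so $u(T-t)$ solves
\eqref{eq:gen} on $[0,T[$. We keep the reversed time. By
\eqref{eq:U1} and \eqref{eq:U2}, all the derivatives of $u$ are $O(\jX^{-N})$,
locally uniformly in $t>0$. Since $N>n/2$, $u$ is smooth with values in
$H^\infty$.

The function $U$ is smooth on $\{\rho>0\}$ and is bounded where $\rho$ is
bounded below, while $w$ vanishes to infinite order at $t=0$. This proves the
first point. For $\rho\le1$, we have $a=e^{\Phi-\Phi_0}-1+w/S$, and the second
point follows from \eqref{eq:U3} and Proposition~\ref{prop:w}.

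We have $|S|\le\|Q\|_{L^\infty}t^{-1/(2\sigma)}$, and this value is reached for
$z\in K$ and some $x=O(\sqrt t)$. The first two points then give the behavior
of the $L^\infty$ norm. Finally, $Q$ is not constant on the unit ball, since
$\RE\mu\ne0$. So for some $c>0$,
\[
 \int_{|x|\le\sqrt s}|\nabla_xS|^2dx=c\,s^{s_c-1},\qquad
 \int_{|x|\le\sqrt s}|S|^2dx=O(s^{s_c}).
\]
If $h(z)\le t$, then $t\le s\le2t$. For small $t$, the second point yields
\[
 \|\nabla_xu(t)\|_{L^2}^2\ge c'\,t^{s_c-1}\,
 \big|\{z\in\R^k:\ h(z)\le t\}\big| .
\]
Since $h$ vanishes to infinite order on $K\neq\emptyset$, this measure is at
least $c_\delta t^\delta$ for every $\delta>0$. Choosing $\delta<1-s_c$ shows
that $\|\nabla_xu(t)\|_{L^2}\to\infty$.
\end{proof}

\end{document}
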